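\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N_0}
\newcommand{\cd}{\mathcal D}

\begin{document}

\title{An exact answer to a distinct distances problem:\\
optimality of the square grid for typical $\ell_p$ norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Erd\H os' problem of minimizing the number of distinct distances
among $n$ points of the plane, with distances measured in the $\ell_p$ norm.
For all but countably many exponents $p>1$, we prove that the minimum is
$\frac12(n+\sqrt n)+O(n^{1/4})$. If $n=m^2$ is large, then the minimum is exactly
$\frac12m(m+1)-1$, and only square grids attain it.

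For the same exponents, we solve the inverse problem: a set of $n$ points with at
most $Kn$ distances, $K\ge2$, has at most $K^Cn$ differences, where $C$ is an
absolute constant.

The main obstacle is that one distance may be realized by many unrelated vectors.
We control such coincidences by combining a valuation due to Adiprasito and
Buci\'c with a separation of variables on dense sets of pairs.
\end{abstract}

\section{Introduction}

Let $p\in(1,+\infty)$ be a given exponent, and let $\R^2$ carry the norm
$\|z\|:=(|z_1|^p+|z_2|^p)^{1/p}$. We are concerned with the following problem:

\medskip\noindent
{\bf (DP)} \ Minimize the number of distinct distances
\[
D(P):=\big|\{\|a-b\|:\ a,b\in P,\ a\ne b\}\big|
\]
among all sets $P\subset\R^2$ having $n$ points.

\medskip\noindent
The minimal value is denoted by $D_p(n)$. Natural competitors are the
\emph{square grids of side $m$}, by which we mean the sets
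\[
\{a+ie+je':\ i,j\in\Z,\ 0\le i,j<m\},
\]
where $e\neq0$ is parallel to a coordinate axis or to one of the diagonals
$z_2=\pm z_1$, and $e'$ is obtained from $e$ by a quarter turn. The norm is
invariant under the group $G$ of the eight signed permutations of the
coordinates, so such a grid has at most $\frac12m(m+1)-1$ distances.

For $p=2$, problem {\bf (DP)} was posed by Erd\H os \cite{E46}. The grid then has
only $O(n/\sqrt{\log n})$ distances, and Guth and Katz \cite{GK} proved the lower
bound $cn/\log n$. Erd\H os \cite{E86} also asked whether optimal sets must have a
lattice structure, and whether they contain $c\sqrt n$ collinear points. For
other exponents, incidence geometry gives lower bounds of order $n^{4/5}$
\cite{Gari} and, for integer $p$, of order $n^{6/7-\varepsilon}$ \cite{Poly};
see also \cite{MS}. Alon, Buci\'c and Sauermann \cite{ABS} showed that the
minimum is $(1-o(1))n$ for a norm which is generic in the sense of Baire, but this
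gives no information on a prescribed one-parameter family. Recently, addressing a
question of Matou\v sek \cite{Mat}, Adiprasito and Buci\'c \cite{AB} proved that,
for all but countably many $p$, one distance occurs $O(n\log^2n)$ times among $n$
points. This implies $D_p(n)\ge cn/\log^2n$.

For the same exponents as in \cite{AB}, we prove in Theorem \ref{main} that
\[
D_p(n)=\frac{n+\sqrt n}{2}+O(n^{1/4}),\qquad
D_p(m^2)=\frac{m(m+1)}2-1\quad\text{for all large }m.
\]
For large $n=m^2$, the square grids are the only minimizers. For every large $n$,
each minimizer lies in a square grid of side $\sqrt n+O(n^{1/4})$, so both
structural questions of Erd\H os have a positive answer for these norms. A
countable dense set of exponents really has to be excluded (see Example 2). The
proof gives no numerical threshold for $n$, and it does not cover exponents such
as $p=3$.

The methods available for other norms do not carry over to {\bf (DP)}. The argument
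of \cite{GK} needs a continuous group of rotations. The argument of \cite{ABS}
needs the number of coincidences between lengths in a rational vector space to
grow only linearly with the dimension, and the examples of \cite{AB} show that
this fails for every $p$. We therefore do not estimate the multiplicity of each
distance. Instead, we show that if there are few distances, then the coordinates
of $a-b$ factor, for many pairs, into a function of one endpoint and a function
of $\|a-b\|$. A comparison of two endpoints then produces additive structure.

We proceed in three stages. In Section 2, we fix the algebraic setting and prove
that sets with few distances have few differences. In Section 3, we deduce that
nearly optimal sets fill a convex region of a square lattice. Section 4 contains
the solution of {\bf (DP)}, two examples, and a combinatorial lemma which
accounts exactly for the points missing at the corners of a grid.

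\section{Algebraic setting and results for sets with few distances}

A real number is \emph{exponentially algebraic} if it is a coordinate of a
nonsingular real zero of $k$ polynomials with rational coefficients in
$t_1,\dots,t_k,e^{t_1},\dots,e^{t_k}$, for some $k$. There are countably many
such numbers, and we call every other $p>1$ \emph{typical}. The only property of
typical exponents that we use is the following result of Adiprasito and Buci\'c
\cite[Proposition 12]{AB}. It rests on the Schanuel property of Bays, Kirby and
Wilkie \cite{BKW}, which comes from Ax's theorem \cite{Ax} and a formal
differentiation with respect to the exponent.

\begin{proposition}\label{val}
Let $p$ be typical, and let $\Gamma$ be a finitely generated multiplicative group
of positive reals. Then the field $F$ generated by $p$ and by all
$\gamma,\gamma^p$ with $\gamma\in\Gamma$ has a valuation $v$, trivial on $\Q$,
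such that the homomorphism
\[
\Gamma\ni\gamma\mapsto\big(\alpha(\gamma),\beta(\gamma)\big)
:=\big(v(\gamma),v(\gamma^p)\big)
\]
is injective.
\end{proposition}

Here $v$ takes values in an ordered abelian group, with $v(st)=v(s)+v(t)$,
$v(s+t)\ge\min\{v(s),v(t)\}$ and $v(0)=+\infty$. In a vanishing sum of nonzero
terms, two terms have the same valuation. Hence nonzero elements with distinct
valuations are linearly independent over $\Q$, and
\begin{equation}\label{dim}
v\text{ takes at most $r$ finite values on a $\Q$-subspace of $F$ of dimension }r.
\end{equation}

We also need five standard facts on finite nonempty sets $A,B,S\subset\R^2$. The
first four can be found in \cite{TV}, and the last in \cite{Bilu}. In them,
$K\ge2$, and $C$ always denotes an absolute constant.

\begin{itemize}
\item[(A1)] (Ruzsa) $|S|\,|A-B|\le|A-S|\,|S-B|$.
\item[(A2)] (Pl\"unnecke--Ruzsa) If $|A+A|\le K|A|$ or $|A-A|\le K|A|$, then
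$|kA-lA|\le K^{k+l}|A|$, where $kA$ is the $k$-fold sumset.
\item[(A3)] (Freiman's lemma) If $|A+A|\le K|A|$, then $A-A$ spans a $\Q$-space
of dimension at most $2K$.
\item[(A4)] (Balog--Szemer\'edi--Gowers) If at least $|A|^2/K$ pairs in $A\times A$
have their difference in a set of size at most $K|A|$, then some $A'\subset A$
satisfies $|A'|\ge K^{-C}|A|$ and $|A'+A'|\le K^C|A|$.
\item[(A5)] (Freiman's theorem) If $|A+A|\le K|A|$, then $A$ lies in a translate
of $\phi(R)$, where $R=\prod_{i=1}^r\{0,\dots,N_i\}$, the homomorphism
$\phi:\Z^r\to\R^2$ is injective on $R-R$, and $r$ and $|R|/|A|$ are bounded in
terms of $K$.
\end{itemize}

Our first result is a converse to the obvious inequality $D(P)\le\frac12|P-P|$.

\begin{theorem}\label{inverse}
There is an absolute constant $C$ with the following property. If $p$ is typical,
$K\ge2$, and a set $P$ of $n$ points satisfies $D(P)\le Kn$, then
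$|P-P|\le K^Cn$.
\end{theorem}

\noindent{\bf Remark:} By (A2) and (A5), the sets with $O(n)$ distances are
therefore exactly the subsets of positive density of generalized arithmetic
progressions of bounded rank.

\medskip
We fix some notation for the proof. Let $\cd$ be the set of distances of $P$. We
apply Proposition \ref{val} to the group $\Gamma$ generated by $\cd$ and by the
absolute values of the nonzero coordinates of the vectors in $P-P$. After a
translation, $0\in P$, so that $P\subset F^2$. We write $s\gtrsim t$, or
$t\lesssim s$, if $s\ge K^{-C}t$. In the lemmas below, the exponents implicit in
the conclusion depend only on those implicit in the hypothesis.

For $(a,b)\in P\times P$, we set
\[
x:=|a_1-b_1|,\qquad y:=|a_2-b_2|,\qquad \delta:=\|a-b\|,\qquad
\text{so that }x^p+y^p=\delta^p.
\]
Given $\emptyset\ne Q\subset P$, a \emph{graph} is a set $E\subset Q\times P$ on
which $xy\ne0$. It is \emph{dense} if $|E|\gtrsim|Q|n$, and $b$ is a
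\emph{neighbor} of $a$ if $(a,b)\in E$. A function from $E$ to an abelian group
\emph{splits on the left} if it has the form $g(a)+f(\delta)$, and it
\emph{splits on the right} if it has the form $g(b)+f(\delta)$. For the group
$\Gamma$, the sums are read as products.

If the function takes its values in a subgroup, then $g$ and $f$ can be chosen in
that subgroup. Indeed, consider the bipartite graph formed by the occurring pairs
of arguments of $g$ and $f$. On each component, we shift $g$ and $f$ by opposite
constants so that one value of $g$ vanishes, and then we propagate along the
edges. In particular, by Proposition \ref{val},
\begin{equation}\label{lift}
\rho:E\to\Gamma\text{ splits on a given side if }\alpha(\rho)\text{ and }
\beta(\rho)\text{ do.}
\end{equation}

Splittings will be produced by the following elementary observation.

\begin{lemma}\label{ultra}
Let $\xi,\xi'$ be independent $F$-valued random variables on a finite probability
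space, and suppose that $\xi\ne\xi'$ on an event of probability $\eta>0$. Then
there is a subevent of probability at least $\eta^2/32$ on which $v(\xi-\xi')$ is
a function of $\xi$ alone, or a function of $\xi'$ alone.
\end{lemma}

\begin{proof}
Let $\mu$ be the sum of the laws of $\xi$ and $\xi'$. Put $\lambda:=v(\xi-\xi')$
and $B:=\{t:v(t-\xi)\ge\lambda\}$. The balls around a fixed $\xi$ are nested, and
$\xi'\in B$. Hence $\mu(B)\le\eta/2$ has probability at most $\eta/2$, and we
discard these outcomes.

The spheres $\{t:v(t-\xi)=\lambda\}$ and $\{t:v(t-\xi')=\lambda\}$ cover $B$, so
one of them has mass greater than $\eta/4$. By symmetry, we may assume that the
first one does so on a subevent of probability at least $\eta/4$. For each $\xi$,
there are at most $8/\eta$ such values of $\lambda$, and we keep the most likely
one.
\end{proof}

Next, we show what a splitting gives.

\begin{lemma}\label{pins}
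Suppose that $\alpha(x)$ and $\alpha(y)$ split on the left on a dense graph
$E\subset Q\times P$. Then one of the following holds:

\noindent{\bf (i)} some line contains a point $a\in Q$ and $\gtrsim n$ of its
neighbors;

\noindent{\bf (ii)} on a dense subgraph, $(x,y)$ is a function of $\delta$.
\end{lemma}

\begin{proof}
Since $x^p+y^p=\delta^p$, one of the ratios $x/\delta$, $y/\delta$, $y/x$ lies in
$\ker\beta$. Keeping a third of the edges, we may assume that it is always the
same ratio $\rho$. By \eqref{lift}, $\rho=g_0(a)f_0(\delta)$ with factors in
$\Gamma$. Thus $(a,\delta)$ determines $(x,y)$, and so it determines $b$ up to
four choices. The occurring pairs $(a,\delta)$ therefore number $\gtrsim|Q|n$,
which is a proportion $\gtrsim1$ of $Q\times\cd$.

For a suitable fixed sign, the numbers $x^p,y^p,\delta^p$ are proportional, in a
fixed order, to $1$, $\rho^p$ and $1\pm\rho^p$. Moreover,
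\[
v(1\pm\rho^p)=\beta(f_0(\delta))+v\big(f_0(\delta)^{-p}\pm g_0(a)^p\big).
\]
By Lemma \ref{ultra}, applied to the uniform measure on $Q\times\cd$, this
function splits on the left on a dense subgraph. So do $\beta(x)$ and $\beta(y)$,
and \eqref{lift} yields there
\[
x=g_1(a)f_1(\delta),\qquad y=g_2(a)f_2(\delta).
\]

By the Cauchy--Schwarz inequality, there are $a_0\in Q$ and $\gtrsim|Q|$ points
$a\in Q$ such that, for each of them, $\gtrsim n$ distances occur in this subgraph
both at $a$ and at $a_0$. Any such distance satisfies
\[
\big(g_1(a)^p-g_1(a_0)^p\big)f_1(\delta)^p+
\big(g_2(a)^p-g_2(a_0)^p\big)f_2(\delta)^p=0.
\]
If both coefficients vanish for all of these points $a$, then {\bf (ii)} holds.
Otherwise, $f_2(\delta)/f_1(\delta)$ has the same value for $\gtrsim n$ distances
occurring at $a_0$. The corresponding neighbors of $a_0$ lie on two lines through
$a_0$, which gives {\bf (i)}.
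\end{proof}

The functions $\alpha(x)$ and $\alpha(y)$ may at first split on opposite sides.
The next lemma moves a splitting from one side to the other.

\begin{lemma}\label{switch}
Suppose that $x$ splits on the left on a dense graph $E\subset P\times P$. Then
either some line contains $\gtrsim n$ points of $P$, or $\alpha(x)$ splits on the
right on a dense subgraph.
\end{lemma}

\begin{proof}
We may assume that $a_1-b_1$ and $a_2-b_2$ have constant signs on $E$. Absorbing a
sign into $f$, we have $a_1-b_1=g(a)f(\delta)$, and distinct neighbors of $a$ are
at distinct distances from $a$.

There are $\gtrsim n$ points $a$ having $\gtrsim n$ neighbors. Fix one of them. If
half of its neighbors lie on a vertical line, we are done. Otherwise, we apply
Lemma \ref{ultra}, with $\eta\ge1/2$, to the first coordinates of two independent
random neighbors. We obtain $\gtrsim n$ neighbors $b$, and for each of them a
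finite value $\lambda=\lambda(a,b)$, such that
\begin{equation}\label{pop1}
v(b_1-b_1')=\lambda\quad\text{for $\gtrsim n$ neighbors $b'$ of $a$.}
\end{equation}
With $\delta':=\|a-b'\|$, we have $b_1-b_1'=g(a)(f(\delta')-f(\delta))$, whence
\begin{equation}\label{pop2}
v\big(f(\delta)-f(\delta')\big)=\lambda-v(g(a))\quad
\text{for $\gtrsim n$ distances $\delta'\in\cd$.}
\end{equation}
Since $|P|=n$, \eqref{pop1} confines $\lambda$ to a list of $\lesssim1$ values
that depends only on $b$. Since $|\cd|\le Kn$, \eqref{pop2} confines
$\lambda-v(g(a))$ to a list of $\lesssim1$ values that depends only on $\delta$.
We choose at random one entry $\lambda_1(b)$, respectively $\lambda_2(\delta)$,
from each list. For some choice, both entries are the correct ones on a dense
subgraph, and there $\alpha(x)=\lambda_1(b)-\lambda_2(\delta)+v(f(\delta))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
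We first claim that
\begin{equation}\label{energy}
\text{$\gtrsim n^2$ pairs in $P\times P$ have their difference in a set of size
$\lesssim n$.}
\end{equation}
A line through the origin contains at most $2|\cd|+1$ vectors of $P-P$. Hence
\eqref{energy} holds if some line contains $\gtrsim n$ points of $P$. It also
holds in case {\bf (ii)} of Lemma \ref{pins} with $Q=P$. Since we may reverse all
pairs, it suffices to find either such a line, or a dense graph in $P\times P$ on
which $\alpha(x)$ and $\alpha(y)$ split on the same side.

Unless a horizontal or vertical line contains at least $n/4$ points, half of the
pairs satisfy $xy\ne0$. Two applications of Lemma \ref{ultra} give a dense graph
on which each of $\alpha(x)$, $\alpha(y)$ depends on one endpoint only. If it is
the same endpoint, we are done. So we assume that $\alpha(x)$ depends only on
$a$, and $\alpha(y)$ only on $b$. As before, we may assume that one fixed ratio
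among $x/\delta$, $y/\delta$, $y/x$ lies in $\ker\beta$ on the whole graph.

By \eqref{lift}, $x$ splits on the left in the first case, and $y$ splits on the
right in the second. In the third case, $\alpha$ is injective on $\ker\beta$, and
the argument preceding \eqref{lift} gives $y/x=g(a)h(b)$ with factors in
$\ker\beta$. Then
\[
\beta(x)=\beta(y)=\beta(\delta)-v\big(g(a)^{-p}+h(b)^p\big).
\]
By Lemma \ref{ultra}, the last term depends only on $a$, or only on $b$, on a
dense subgraph. So, once more, $x$ splits on the left or $y$ splits on the right.

These two possibilities are exchanged by reversing the pairs and swapping the
coordinates, so we assume the first. Lemma \ref{switch} now provides either the
required line, or a dense subgraph on which both $\alpha(x)$ and $\alpha(y)$
split on the right. This proves \eqref{energy}.

By (A4) and (A3), there is $P'\subset P$ such that $|P'|\gtrsim n$,
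$|P'+P'|\lesssim n$, and $P'-P'$ spans a $\Q$-space of dimension $\lesssim1$. Let
$Q_0\subset P$ be maximal with the property that the sets $a-P'$, $a\in Q_0$, are
pairwise disjoint. Then $P\subset Q_0+P'-P'$, and (A2) gives
$|P-P|\lesssim|Q_0|^2n$. It remains to show that $|Q_0|\lesssim1$.

Let $\varepsilon:=K^{-C_0}$, with a large absolute constant $C_0$. We may assume
that $\varepsilon n\ge2$, since otherwise $n\lesssim1$. Call a line \emph{rich}
if it contains at least $\varepsilon n$ points of $P'$. Counting pairs, we see
that there are at most $2/\varepsilon^2$ rich lines. For a rich line $\ell$, the
sets $a-(P'\cap\ell)$, $a\in Q_0\cap\ell$, are disjoint and lie on one line
through the origin. Hence $|Q_0\cap\ell|\,\varepsilon n\le2|\cd|+1$, and
altogether $\lesssim1$ points of $Q_0$ lie on rich lines.

Let $Q$ consist of the other points of $Q_0$, and suppose that $Q\ne\emptyset$.
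For $a\in Q$, we have $xy\neq0$ for at least $|P'|-2\varepsilon n\ge|P'|/2$ points
$b\in P'$. By \eqref{dim}, the pair $(\alpha(x),\alpha(y))$ takes $\lesssim1$
values on them, and we keep the most frequent one. This defines a dense graph,
contained in $Q\times P'$, on which $\alpha(x)$ and $\alpha(y)$ depend only on
$a$. The lower bound for its density does not depend on $C_0$. So, for large
$C_0$, case {\bf (i)} of Lemma \ref{pins} would put a point of $Q$ on a rich
line, and case {\bf (ii)} must hold. Since distinct edges have distinct
differences $a-b$, we conclude that $|Q|n\lesssim4|\cd|$, that is,
$|Q|\lesssim1$.
\end{proof}

\section{Necessary conditions for optimality}

In this section, we consider a sequence of sets $P$ with $n=|P|\to\infty$. Each
set may have its own typical exponent, and we suppress the index. To avoid
repeated extraction of subsequences, we fix a free ultrafilter on the indices.
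Limits and the symbols $o,O$ refer to this ultrafilter, and statements are
asserted for a set of indices belonging to it. In particular, an object with
finitely many possible values may be regarded as independent of the index.

Let $A\subset\Z^k$ lie in a box $\prod_i[-O(N_i),O(N_i)]$, where all
$N_i\to\infty$. We divide the $i$th coordinate by $N_i$ and give each point the
mass $1/(N_1\cdots N_k)$. The rescaled sets have a compact Hausdorff limit
$\Omega_A$. The measures converge weakly to a measure with a density
$0\le\varrho_A\le1$, which vanishes outside $\Omega_A$.

\begin{theorem}\label{lattice}
Suppose that $D(P)\le(\frac12+o(1))n$. Then, after a translation, $P$ lies in a
lattice $\Z e+\Z e'$, with $e,e'$ as in the definition of a square grid.
Moreover, if this lattice is identified with $\Z^2$ and $N_1=N_2=\sqrt n$, then
$\Omega:=\Omega_P$ is a $G$-invariant convex body of area $1$, and
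$\varrho_P=1_\Omega$.
\end{theorem}

The proof needs two lemmas. The first one locates the coincidences that are not
explained by symmetry.

\begin{lemma}\label{lines}
Let $p$ be typical, and let the coordinates of the vectors in $P-P$ span a
$\Q$-space of dimension $r\ge1$. Then there are $O(r^4)$ exceptional lines through
the origin with the following property: if $z,z'\in P-P$, $\|z\|=\|z'\|$, and $z$
lies on no exceptional line, then $z'\in Gz$.
\end{lemma}

\begin{proof}
We use $\Gamma$, $F$ and $v$ from Section 2. Fix nonzero $c_1,\dots,c_j\in F$, and
consider the solutions $\gamma\in\Gamma^j$ of $\sum_ic_i\gamma_i^p=0$ which have
prescribed values $\alpha(\gamma_i)$ and no vanishing proper subsum. We claim
that, up to a common factor, their number is bounded in terms of $j$. Indeed, two
terms, with indices $i\ne l$, have the same valuation. This determines
$\beta(\gamma_i/\gamma_l)$, and hence $\gamma_i/\gamma_l$ itself. If $j=2$, we are
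done. If $j>2$, we merge the two terms into a nonzero one and use induction.

We declare the axes to be exceptional. If $z$ is off the axes and
$z'\notin Gz$, then the equation $|z_1|^p+|z_2|^p-|z_1'|^p-|z_2'|^p=0$ has three
or four nonzero terms, and no proper subsum of these vanishes. By \eqref{dim} and
the claim, there are $O(r^4)$ possibilities for $|z_2/z_1|$.
\end{proof}

The second lemma is a slicing estimate of a kind that goes back to Freiman
(compare \cite{GS}). Its proof, and not only its statement, will be used in
Section 4.

\begin{lemma}\label{rows}
Let $A_1,\dots,A_u$ be, in their natural order, the nonempty sections of $P$ by
the lines of a fixed direction, and put $f_i:=|A_i|+|A_{u+1-i}|$. Then
\begin{equation}\label{rowineq}
|P-P|\ge4n-f_1-(2u-1).
\end{equation}
\end{lemma}

\begin{proof}
Let $h_1<\dots<h_u$ be the heights of the sections. The set $A_i-A_{u+1-i}$ has
at least $f_i-1$ elements and lies at height $y_i:=h_i-h_{u+1-i}$. For $i<u$, both
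$A_{i+1}-A_{u+1-i}$ and $A_i-A_{u-i}$ lie at heights strictly between $y_i$ and
$y_{i+1}$, and one of them has at least $\frac12(f_i+f_{i+1})-1$ elements. We have
thus selected $2u-1$ distinct heights. Adding the bounds, and using
$\sum_if_i=2n$ and $f_1=f_u$, we obtain \eqref{rowineq}.
\end{proof}

Steps 2 and 3 below are a version, for difference sets, of Freiman's
$2^k$-theorem \cite{Bilu} and of the stability theorem for sumsets in \cite{HST}.
We prove what we need directly.

\begin{proof}[Proof of Theorem \ref{lattice}]
Put $\Delta:=P-P$. By Theorem \ref{inverse}, (A2) and (A3), we have
$|kP-lP|=O(n)$ for fixed $k,l$, and Lemma \ref{lines} gives $O(1)$ exceptional
lines.

\medskip\noindent\emph{Step 1: lines contain few differences.}
Let $\ell$ be a line through the origin for which $A:=\Delta\cap\ell$ has the
largest size $L$. Suppose that $L/\sqrt n\to\infty$. Any other line through the
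origin contains at most $|\Delta+\Delta|/L=o(n)$ vectors of $\Delta$. If $g\in G$
and $g\ell\ne\ell$, then $|A-gA|=L^2$, and (A1) with $S=\Delta\cap g\Delta$ gives
\[
|\Delta\cap g\Delta|\le|\Delta-\Delta|^2/L^2=o(n).
\]
The stabilizer of $\ell$ in $G$ has at most four elements. So, for all but $o(n)$
vectors $z\in\Delta\setminus\ell$, at most four vectors of $\Delta$ have the norm
$\|z\|$, and none of them lies on $\ell$. Hence
\[
D(P)\ge\frac{L-1}2+\frac{|\Delta|-L}4-o(n)=\frac{|\Delta|+L}{4}-o(n).
\]
We apply Lemma \ref{rows} in the direction of $\ell$. Here $f_1\le L+1$ and
$uL\le|P+A|=O(n)$. Therefore $|\Delta|+L\ge4n-o(n)$, and $D(P)\ge n-o(n)$, a
contradiction.

Thus $L=O(\sqrt n)$. The exceptional lines then contain $o(n)$ vectors of
$\Delta$, and Lemma \ref{lines} yields
\begin{equation}\label{four}
|\Delta|\le|G\Delta|\le8D(P)+o(n)\le4n+o(n).
\end{equation}

\noindent\emph{Step 2: the set lies in a lattice.}
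Let $A,B\subset\Z^k$ be nonempty and rescaled as above. For $s\in\Omega_B$, the
inclusions $A-b\subset A-B$ give $\varrho_{A-B}\ge\varrho_A(\cdot+s)$ almost
everywhere. Suppose that $\{\varrho_A>t\}$ has positive measure, and let $S_t$ be
a $\sigma$-compact subset of full measure that consists of density points. Then
every point of $S_t-\Omega_B$ is a density point of $\{\varrho_{A-B}>t\}$. By the
Brunn--Minkowski inequality,
\begin{equation}\label{BM}
|\{\varrho_{A-B}>t\}|\ge|S_t-\Omega_B|
\ge\big(|\{\varrho_A>t\}|^{1/k}+|\Omega_B|^{1/k}\big)^k.
\end{equation}
Exchanging $A$ and $B$ if necessary, we may assume that
$|\Omega_B|\ge|\Omega_A|$. Integration over $t>0$ then gives
\begin{equation}\label{BM2}
|A-B|\ge2^k\min\{|A|,|B|\}-o(N_1\cdots N_k).
\end{equation}

By (A5), we may identify $P$ with a subset of a box
$\prod_{i=1}^r\{0,\dots,N_i\}$ of size $O(n)$, without changing $|P-P|$. Some line
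in the $i$th direction contains $\ge cN_i$ points of $P$, with $c>0$ fixed, so
$N_i=O(\sqrt n)$ by Step 1. Let $N_1,\dots,N_k$ be the unbounded sides. Then
$k\ge2$, because the box has at least $n$ points.

Fixing the other $r-k$ coordinates, we divide $P$ into nonempty fibers $P_j$,
$j\in J$, where $J\subset\Z^{r-k}$ is a fixed finite set. Put
$\theta_j:=\lim|P_j|/n$, and let $\theta_{j_0}$ be the largest of these numbers.
The sets $P_j-P_{j_0}$ are disjoint, so \eqref{four} and \eqref{BM2} imply
\[
4\ge\sum_{j\in J}\lim\frac{|P_j-P_{j_0}|}n
\ge\sum_{j\in J}\max\{2^k\theta_j,\theta_{j_0}\}\ge2^k.
\]
Hence $k=2$, every $\theta_j$ is positive, and these sets exhaust $\Delta$ up to
$o(n)$ vectors. It follows that $J-J=J-j_0$, which forces $|J|=1$. Since $P$ is not
collinear, the two remaining generators are linearly independent in $\R^2$. From
now on, we regard $P$ as a subset of $\Z^2$ of diameter $O(\sqrt n)$, and we
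rescale by $\sqrt n$.

\medskip\noindent\emph{Step 3: the set fills a convex body.}
Let $\Omega:=\Omega_P$ and $\theta:=\operatorname{ess\,sup}\varrho_P$. We have
$\int\varrho_P=1$ and $\int\varrho_\Delta\le4$. Integrating \eqref{BM}, with
$A=B=P$, over $0<t<\theta$, we find that
\[
\varrho_P=\theta1_\Omega,\qquad\varrho_\Delta\le\theta,\qquad|\Delta|=4n+o(n),
\]
and that equality holds in \eqref{BM} for almost every such $t$. Two sets of
positive measure give equality in the Brunn--Minkowski inequality only if they are
homothetic convex bodies with null sets removed (see \cite{Gard}). Thus the
compact set $\Omega$ is a centrally symmetric convex body.

Call a sequence of vectors $z\in\Z^2$ \emph{short} if $z=o(\sqrt n)$. Call it a
\emph{period} if, in addition, $|P\cap(P+z)|=n-o(n)$. The periods form a subgroup
of the group of short sequences. Every short difference $a-a'$ of points of $P$
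is a period. Indeed, the limit density of $(P-a)\cup(P-a')\subset\Delta$ is at most
$\theta$ and is supported in one translate of $\Omega$, so this union has $n+o(n)$
points.

More than $1/\theta$ short translates of $P$ cannot be pairwise disjoint. Hence
the group of periods has a finite index $q$, and it contains all $q$-fold
multiples of short sequences. Consequently, there is a fixed lattice
$q\Z^2\subset\Lambda\subset\Z^2$ such that the periods are exactly the short
sequences in $\Lambda$.

Since $\Omega$ is connected, any two points of $P$ are joined by a chain in $P$
whose steps are uniformly $o(\sqrt n)$. All of these steps lie in $\Lambda$, since
otherwise we could select a short difference that is not a period. So $P$ lies in
one coset of $\Lambda$. After a translation and a fixed linear change of
coordinates, we may assume that $\Lambda=\Z^2$.

Suppose that $\theta<1$. A shortest $z\in\Z^2$ with
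$|P\cap(P+z)|<\frac12(1+\theta)n$ is not a period, so its Euclidean length is at
least $\varepsilon\sqrt n$ for a fixed $\varepsilon>0$. On the other hand, since
$\varrho_P\le\theta$, the average of $|P\cap(P+z)|/n$ over the lattice vectors of
length less than $\varepsilon\sqrt n$ has a limit not exceeding $\theta$. This is
a contradiction. Hence $\theta=1$ and $|\Omega|=1$.

We translate $P$ so that $\Omega=-\Omega$. If $z/\sqrt n$ tends to an interior
point of $2\Omega$, then the limit densities of $P$ and $P+z$ add up to $2$ on an
open set, so these sets meet. Therefore
\begin{equation}\label{full}
\Z^2\cap\sqrt n\,T\subset\Delta\quad
\text{for every compact }T\subset\operatorname{int}(2\Omega).
\end{equation}

\noindent\emph{Step 4: symmetry.}
Let $g\in G$, written as a real matrix in the present coordinates. By
\eqref{four} and $|\Delta|=4n+o(n)$, it maps all but $o(n)$ points of $\Delta$
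into $\Delta$. By \eqref{full}, every lattice vector of length at most $c\sqrt n$
is a difference of two such points, for some fixed $c>0$. Its image is thus an
integer vector of length $O(\sqrt n)$. So $g$ is an integer matrix with bounded
entries, which we may regard as fixed, and $g\Omega=\Omega$.

A lattice in the original plane that is invariant under the quarter turn has a
basis $e,e'$ consisting of a shortest Euclidean vector and its quarter turn. The
group $G$ permutes the shortest vectors $\pm e,\pm e'$, so it acts on this basis
as the group of signed permutations. Since the matrices are fixed, one change of
basis achieves this form of the action for all indices. In such a basis, the
second vector is a quarter turn of the first, and the first is fixed by a
reflection in $G$. It is therefore parallel to an axis or to a diagonal.
\end{proof}

\section{The minimal value and a corner lemma}

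We can now state the solution of {\bf (DP)}.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that the following holds for every
typical $p$ and every $n\ge n_0$, with $m:=\lceil\sqrt n\,\rceil$.

\noindent{\bf (i)} We have
\[
\frac{n+m}2-1\le D_p(n)\le\frac{n+m}2+2\sqrt m+1.
\]

\noindent{\bf (ii)} Every minimizer lies in a square grid of side at most
$m+4\sqrt m+4$.

\noindent{\bf (iii)} If $n=m^2$, then $D_p(n)=\frac12m(m+1)-1$, and the minimizers
are exactly the square grids of side $m$.
\end{theorem}

The first of the next two examples proves the upper bound. The second shows that
the restriction on $p$ cannot be dropped.

\medskip\noindent{\bf Example 1.}
From $\{0,\dots,m-1\}^2$, we remove the points with $i+j<c$, together with the
corresponding triangles at the other three corners. For an integer
$0\le c\le m/2$, this leaves $n_c:=m^2-2c(c+1)$ points. Their differences satisfy
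$|z_1|,|z_2|\le m-1$ and $|z_1|+|z_2|\le2(m-1-c)$. Hence they fall into at most
\[
\frac{m(m+1)}2-c(c+1)=\frac{n_c+m}2
\]
orbits of $G$, including $\{0\}$. Given a large $n$, we take the largest $c$ with
$n_c\ge n$. Then $c\le\sqrt m$ and $n_c<n+4(c+1)$, and any $n$ of these points
give the upper bound in {\bf (i)}. If $n=n_c$, the lower bound in {\bf (i)} is
attained.

\medskip\noindent{\bf Example 2.}
Let $a<b<2a$ be positive integers, and let $p:=\log2/\log(b/a)$. Then
$\|(a,a)\|=\|(b,0)\|$, so the grid $\{0,\dots,m-1\}^2$ has fewer than
$\frac12m(m+1)-1$ distances whenever $m>b$. These exponents are dense in
$(1,+\infty)$.

\medskip
For the exact lower bound, we must know how many distances can be saved by
deleting points near two opposite corners of a grid. This is the content of the
following lemma. Its proof begins with a standard compression (see, e.g.,
\cite{BL}).

\begin{lemma}\label{corner}
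Let $X,Y\subset\N^2$ be finite, and let $U\subset\N^2$ be disjoint from
$(\N^2\setminus X)+(\N^2\setminus Y)$. If $k$ points of $U$ have two equal
coordinates, then
\[
|U|+k\le2(|X|+|Y|).
\]
\end{lemma}

\begin{proof}
If $(i,j)\in U$ and $0\le t\le j$, then row $t$ of $X$ and row $j-t$ of $Y$ have
together at least $i+1$ points. The hypothesis therefore persists when each row of
$X$ and $Y$ is replaced by the initial segment of the same size. We then do the
same with the columns, after which $X$ and $Y$ are closed under decreasing the
coordinates. Let $A,B$ be their complements in $\N^2$. Enlarging $U$, we may
assume that $U=\N^2\setminus(A+B)$, which is also closed under decreasing the
coordinates.

Call $i+j$ the degree of $(i,j)$. Let $r,s$ be the least degrees occurring in
$A,B$, and put $d:=r+s$. For $t\ge0$, let $\xi_t$ be the number of points of $X$ of
degree $r+t$, let $\eta_t$ be the number of points of $Y$ of degree $s+t$, and put
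$\zeta_t:=\xi_t+\eta_t$. Then
\[
2(|X|+|Y|)=r(r+1)+s(s+1)+2\sum_{t\ge0}\zeta_t.
\]
The points of $A$ of degree $r+t$ and those of $B$ of degree $s+t'$ form nonempty
subsets of parallel lines. Their sumset has at least
$d+t+t'+1-\xi_t-\eta_{t'}$ elements, so $U$ has at most $\xi_t+\eta_{t'}$ points of
degree $d+t+t'$. In particular, it has at most $\zeta_t$ points of degree $d+2t$,
and at most $\frac12(\zeta_t+\zeta_{t+1})$ points of degree $d+2t+1$. Hence
$|U|\le\frac12d(d+1)+2\sum_t\zeta_t-\frac12\zeta_0$, that is,
\begin{equation}\label{gain}
2(|X|+|Y|)-|U|\ge\frac{(r-s)^2+d+\zeta_0}2.
\end{equation}

The square $\{0,\dots,k-1\}^2$ lies in $U$, while some point of degree $d$ does
not. So $d\ge k$. Counting the points of degree $d$ in this square, we find that
$\zeta_0\ge2k-1-d$. The left-hand side of \eqref{gain} is thus an integer not
smaller than $k-\frac12$, and the assertion follows.
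\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that, for large $n$, every minimizer $P$ lies in a square grid of some
side $H+1$ such that
\begin{equation}\label{goal}
2D(P)+2\ge n+H+1.
\end{equation}
Since $H+1\ge m$, assertions {\bf (i)} and {\bf (ii)} then follow from Example 1.
If $n=m^2$, then comparison with a grid gives $2D(P)+2\le n+m$. So $H+1=m$, which
proves {\bf (iii)}.

If this statement failed, there would be a sequence of counterexamples with
$n\to\infty$. We apply to it the conventions of Section 3. By Example 1,
\begin{equation}\label{upper}
8D(P)\le4n+(4+o(1))\sqrt n.
\end{equation}
Hence Theorem \ref{lattice} and \eqref{full} apply, and we use the coordinates
given there. Swapping them if necessary, we assume that the vertical extent $H$
of $P$ is at least its horizontal extent.

In the original plane, all coordinates of the lattice vectors are integer
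multiples of one real number. The $p$th powers of distinct positive integers are
linearly independent over $\Q$: if $\Gamma$ is generated by integers, then
$\alpha=0$ in Proposition \ref{val}, and so $\beta$ is injective. Consequently,
$D(P)+1$ is exactly the number of orbits of $G$ in $G\Delta$, where
$\Delta=P-P$. Let $M_1$ be the number of points of $G\Delta$ on one axis, and
$M_2$ their number on one diagonal. Burnside's formula gives
\begin{equation}\label{burn}
8(D(P)+1)=|G\Delta|+2M_1+2M_2+3.
\end{equation}

\noindent\emph{Step 1: the limit shape is a square.}
Let $w$ be the width of $\Omega$ in the direction of an axis, and let $\tau\ge0$ be
the length of its top face. Since $\Omega\subset[-w/2,w/2]^2$ has area $1$, we have
$w\ge1$. By symmetry and convexity, $\Omega$ contains $(w/2,0)$ and the midpoint
of $(\tau/2,w/2)$ and $(w/2,\tau/2)$. Thus, by \eqref{full},
\[
M_1\ge(2w-o(1))\sqrt n,\qquad M_2\ge(w+\tau-o(1))\sqrt n.
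\]
We apply Lemma \ref{rows} to the horizontal rows of $P$, and denote by
$\mathcal E\ge0$ the difference between the two sides of \eqref{rowineq}. The
Hausdorff convergence gives $u\le(w+o(1))\sqrt n$ and
$f_1\le(2\tau+o(1))\sqrt n$. Inserting the bounds for $M_1$, $M_2$ and $u$ in
\eqref{burn}, we obtain
\[
8D(P)\ge4n+4w\sqrt n+(2\tau\sqrt n-f_1)+\mathcal E-o(\sqrt n).
\]
By \eqref{upper}, $w=1$. Hence $\Omega=[-\frac12,\frac12]^2$, $\tau=1$, and
\begin{equation}\label{tight}
H=(1+o(1))\sqrt n,\qquad f_1=2H+o(H),\qquad\mathcal E=o(H).
\end{equation}
We translate $P$ into $\{0,\dots,H\}^2$. By \eqref{tight}, its bottom row and its
top row have $H-o(H)$ points each.

\medskip\noindent\emph{Step 2: all rows are nearly full.}
Let $0=h_1<\dots<h_u=H$ be the heights of the nonempty rows. Call a height
\emph{large} if $\Delta$ has at least $H/2$ points at this height. The heights
$\pm h_i$ and $\pm(H-h_i)$ are large. By \eqref{full}, so are all integers of
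modulus at most $H/2$.

Suppose that the row at some height $0<t<H$ is empty. If $t\le H/2$, then the
numbers $\pm h_i$ and $\pm t$ are $2u+1$ large heights. Otherwise, this is true of
$\pm(H-h_i)$ and $\pm(H-t)$. Only $2u-1$ heights were counted in the proof of
Lemma \ref{rows}, so $\mathcal E\ge H/2$, contrary to \eqref{tight}.

Hence all rows $R_0,\dots,R_H$ of $P$ are nonempty. Put
$f(s):=|R_s|+|R_{H-s}|$, and choose $s\le H/2$ at which $f$ is minimal. The row of
$\Delta$ at height $H-2s$ was counted with $f(s)-1$ points, so it has at most
$f(s)-1+\mathcal E$ points. It contains both $R_H-R_{2s}$ and $R_{H-2s}-R_0$, whence
\[
f(s)+\mathcal E\ge\frac{f(0)+f(2s)}2\ge\frac{f(0)+f(s)}2.
\]
Thus $f(s)\ge f(0)-2\mathcal E=2H-o(H)$, and every row has $H-o(H)$ points,
uniformly. It follows that $\Delta$ contains all $(i,j)\in\{0,\dots,H\}^2$ with
$i\le H/2$.

\medskip\noindent\emph{Step 3: the corners.}
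Let
\[
U:=\{z\in\{0,\dots,H\}^2:\ (H,H)-z\notin G\Delta\},
\]
and let $k$ be the number of its points with two equal coordinates. The set $U$ is
symmetric under swapping the coordinates, so Step 2 gives
$U\subset T:=\N^2\cap[0,H/2)^2$. Counting orbits, we have
\begin{equation}\label{count}
2(D(P)+1)=(H+1)^2+(H+1)-|U|-k.
\end{equation}
The sets $X:=\{z\in T:(H,H)-z\notin P\}$ and $Y:=T\setminus P$ satisfy the
hypothesis of Lemma \ref{corner}. Indeed, if $z\in U$ were the sum of
$z'\in\N^2\setminus X$ and $z''\in\N^2\setminus Y$, then $z',z''\in T$, and
$(H,H)-z$ would be the difference of the points $(H,H)-z'$ and $z''$ of $P$.

Hence $|U|+k$ is at most twice the number of points missing from $P$ in two
opposite corner regions of the grid. Reflecting $P$ does not change $G\Delta$, so
the same bound holds for the other two corner regions. The four regions are
disjoint, and averaging the two bounds gives $|U|+k\le(H+1)^2-n$. Together with
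\eqref{count}, this is \eqref{goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} {\sc K. Adiprasito, M. Buci\'c}, {\em The unit distance problem in
typical $\ell_p$ norms}. Preprint arXiv:2612.22898 (2026).

\bibitem{ABS} {\sc N. Alon, M. Buci\'c, L. Sauermann}, {\em Unit and distinct
distances in typical norms}. Geom. Funct. Anal. 35, 1--42 (2025).

\bibitem{Poly} {\sc M. AlQady et al.}, {\em Distinct distances with $\ell_p$
metrics}. Comput. Geom. 100 (2022).

\bibitem{Ax} {\sc J. Ax}, {\em On Schanuel's conjectures}. Ann. of Math. 93,
252--268 (1971).

\bibitem{BKW} {\sc M. Bays, J. Kirby, A. J. Wilkie}, {\em A Schanuel property for
exponentially transcendental powers}. Bull. Lond. Math. Soc. 42, 917--922 (2010).

\bibitem{Bilu} {\sc Y. Bilu}, {\em Structure of sets with small sumset}.
Ast\'erisque 258, 77--108 (1999).

\bibitem{BL} {\sc B. Bollob\'as, I. Leader}, {\em Sums in the grid}. Discrete
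Math. 162, 31--48 (1996).

\bibitem{E46} {\sc P. Erd\H os}, {\em On sets of distances of $n$ points}. Amer.
Math. Monthly 53, 248--250 (1946).

\bibitem{E86} {\sc P. Erd\H os}, {\em On some metric and combinatorial geometric
problems}. Discrete Math. 60, 147--153 (1986).

\bibitem{Gard} {\sc R. J. Gardner}, {\em The Brunn--Minkowski inequality}. Bull.
Amer. Math. Soc. 39, 355--405 (2002).

\bibitem{Gari} {\sc J. Garibaldi}, {\em Erd\H os distance problem for convex
metrics}. Ph.D. thesis, University of California, Los Angeles (2004).

\bibitem{GS} {\sc D. Grynkiewicz, O. Serra}, {\em Properties of two-dimensional
sets with small sumset}. J. Combin. Theory Ser. A 117, 164--188 (2010).

\bibitem{GK} {\sc L. Guth, N. H. Katz}, {\em On the Erd\H os distinct distances
problem in the plane}. Ann. of Math. 181, 155--190 (2015).

\bibitem{HST} {\sc P. van Hintum, H. Spink, M. Tiba}, {\em Sets in $\Z^k$ with
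doubling $2^k+\delta$ are near convex progressions}. Adv. Math. 413 (2023).

\bibitem{MS} {\sc L. MacArthur, A. Sheffer}, {\em Distinct distances under
well-behaved norms}. Preprint arXiv:2611.29686 (2026).

\bibitem{Mat} {\sc J. Matou\v sek}, {\em The number of unit distances is almost
linear for most norms}. Adv. Math. 226, 2618--2628 (2011).

\bibitem{TV} {\sc T. Tao, V. Vu}, {\em Additive Combinatorics}. Cambridge
University Press, Cambridge (2006).

\end{thebibliography}

\end{document}
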